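\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathbf i}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[Invariant solenoids for NLS]{Limit periodic solutions and invariant solenoids for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation
\[
\ii u_t+u_{xx}=f(|u|^2)u,\qquad x\in\R/L\Z,
\]
with analytic $f$ and no external parameters. For every $L$, and under a mild condition on $f$ which holds for $f(\rho)=\pm\rho^p$, we prove that each plane wave $\sqrt\rho\,e^{-\ii f(\rho)t}$, of any amplitude, is accumulated by almost periodic solutions whose orbit closures are not tori. These closures are products of a circle and a solenoid, and continuum many topological types occur. If $f$ is a polynomial with at least two nonconstant terms and $L$ avoids a countable set, then every solenoid occurs, and for a dense set of $L$ there are solutions which are themselves limit periodic and not periodic. This gives a counterpart of the theorem of Markus and Meyer for explicit non-integrable PDEs. The solutions are limits of an infinite cascade of subharmonic bifurcations, in which no small divisors appear.
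\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\ii u_t+u_{xx}=f(|u|^2)u,\qquad x\in\R/L\Z,
\end{equation}
where $\ii=\sqrt{-1}$ and $f$ is real analytic on $(0,\infty)$. We always assume that
\begin{equation}\label{H1}
(\rho^2f'(\rho))''\not\equiv0,
\end{equation}
which excludes only the linear combinations of $1$, $\ln\rho$ and $1/\rho$. Our goal is to find almost periodic solutions of \eqref{nls} whose orbit closures are not tori.

The orbit closure of an almost periodic solution is homeomorphic to the Pontryagin dual of its frequency module, which is the group generated by its Fourier exponents in time. It is a torus, of finite or infinite dimension, exactly when this group is free (see \cite{Ba}). KAM theory for PDEs deals with the free case. Finite dimensional tori were obtained by Kuksin \cite{Ku}, Wayne \cite{Wa}, Craig--Wayne \cite{CW} and, for NLS without external parameters, by Kuksin--P\"oschel \cite{KP}. Infinite dimensional tori were constructed, with a potential as an infinite set of parameters, by Bourgain \cite{B96,B05} and P\"oschel \cite{Po}; see also \cite{BMP,Co}. For \eqref{nls} with $f'(0)\ne0$ and small amplitudes, the parameters were removed by Bernier--Gr\'ebert--Robert \cite{BGR}, and Bernier--Procesi \cite{BP} have recently reached tori of full dimension. We refer to \cite{Hu,WY} for other equations. All these constructions rest on non-resonance conditions.

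The simplest non-free modules are the non-cyclic subgroups of $\Q$, such as $\Z[1/2]$ and $\Q$. They satisfy infinitely many resonance relations, and their duals are the solenoids. In finite dimension, motions of this kind go back to Birkhoff \cite{Bi}, and Markus--Meyer \cite{MM} proved that a generic smooth Hamiltonian on a compact symplectic manifold of dimension at least four has every solenoid among its minimal sets. Baroni \cite{Ba} asked for Hamiltonian PDEs having orbit closures homeomorphic to products of circles and solenoids. He found such orbits for the Benjamin--Ono equation by means of its global Birkhoff coordinates, that is, by complete integrability. For non-integrable dispersive equations the following problem has, to our knowledge, remained open:
\vskip6pt
{\it Does a given non-integrable equation, such as the quintic NLS, have almost periodic solutions with non-free frequency module? If so, which solenoids occur?}
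\vskip6pt

We need two definitions. Fix once and for all $r>0$, as large as we please. Let $X$ be the Banach algebra of even functions $y=\sum_{m\in\Z}y_me^{2\pi\ii mx/L}$ with
\[
\|y\|=\sum_m|y_m|e^{r|m|}<\infty .
\]

\begin{defn}
For a non-cyclic subgroup $\Gamma\subset\Q$, the \emph{solenoid} $\Sigma_\Gamma$ is the dual of the discrete group $\Gamma$. A function $v:\R\to X$ is \emph{limit periodic} if it is a uniform limit of continuous periodic functions.
\end{defn}

Recall that the duals of two countable torsion free abelian groups are homeomorphic only if the groups are isomorphic, because the group is the first \v Cech cohomology group of its dual.

\begin{defn}
A global solution of \eqref{nls} is \emph{of type $\Gamma$} if it has the form $u=e^{-\ii\mu t}v$, where $\mu\in\R$ and $v:\R\to X$ is limit periodic with frequency module isomorphic to $\Gamma$. It is \emph{$\epsilon$-close to the plane wave $\rho_0$} if
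\[
|\mu-f(\rho_0)|+\sup_{t\in\R}\|v(t)-\sqrt{\rho_0}\|<\epsilon .
\]
\end{defn}

\begin{thm}\label{thmA}
Assume \eqref{H1} and let $L,\rho_0,\epsilon>0$. There are continuum many non-cyclic groups $\Gamma\subset\Q$, for each of which \eqref{nls} has a solution $u$ such that:
\begin{itemize}
\item[(1)] $u$ is of type $\Gamma$;
\item[(2)] $u$ is $\epsilon$-close to the plane wave $\rho_0$;
\item[(3)] the closure of the orbit of $u$ in $X$ is homeomorphic to $\T\times\Sigma_\Gamma$.
\end{itemize}
The orbit closures obtained for different $\Gamma$ are not homeomorphic.
\end{thm}

\begin{thm}\label{thmB}
Assume in addition that
\begin{equation}\label{H2}
\Theta_f(\rho):=\frac{\rho^2f''(\rho)^2}{f'(\rho)\,(\rho^2f'(\rho))''}\quad\text{is not constant.}
\end{equation}
Then, for all $L$ outside a countable set, all $\rho_0,\epsilon>0$ and \emph{every} non-cyclic $\Gamma\subset\Q$, the equation \eqref{nls} has a solution satisfying (1)--(3).
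\end{thm}

\begin{thm}\label{thmC}
Assume \eqref{H1} and that $\rho f'(\rho)/f(\rho)$ is not constant. Given $\rho_0,\epsilon>0$, there is a dense set of $L>0$ for which \eqref{nls} has a limit periodic, non-periodic solution $\epsilon$-close to the plane wave $\rho_0$. Its orbit closure is a solenoid.
\end{thm}

\begin{rem}
Theorem \ref{thmA} applies to $\pm|u|^{2p}u$ for every $p>0$, in particular to the quintic NLS. The plane wave need not be small or linearly stable. All three theorems apply to every polynomial $f$ with at least two nonconstant terms, for instance to the cubic--quintic NLS. Indeed, $\Theta_f$ tends to $k^2/((k+1)(k+2))$ at $0$ and at $\infty$, where $k$ is respectively the lowest and the highest degree in $f'$, and this quantity is strictly increasing in $k$. Pure powers are not covered by Theorems \ref{thmB} and \ref{thmC}. We do not know whether every solenoid occurs for them, or for the exceptional $L$.
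\end{rem}

Let us describe the proof, taking $L=2\pi$. We work with solutions $v$ whose period $T$ is a multiple of $2\pi$. Their Floquet multipliers accumulate only at two points $e^{\mp\ii cT}$, where $c$ is the mean of the linearized potential. Hence the periodic problem is Fredholm, and its solutions form analytic arcs. If $c$ varies along an arc, then the exponent of a high mode $n$ crosses rational values, and an arc of longer period bifurcates. Two things are needed to repeat this forever.

First, $c$ must vary along the new arc, although the old solution is not explicit. We show that the quadratic coefficient of $c$ in the new amplitude has an explicit nonzero limit as $n\to\infty$, in which the unknown response of the old modes cancels. Second, no other exponent may be resonant with the new period. This includes the small exponents created by earlier bifurcations, about which nothing quantitative is known. We handle them by analyticity, together with a count of primes for Theorem \ref{thmA} and a variation of $L$ for Theorem \ref{thmB}.

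Several ideas are borrowed. Solenoids are obtained as limits of period multiplying orbits in \cite{Bi,MM}. Infinitely many modes are excited successively, with rapidly decreasing amplitudes, in \cite{B96,Po,BGR}. Rational periods are a classical way to avoid small divisors \cite{Ra}, and each single step is a bifurcation from a simple eigenvalue \cite{CR}. Lemma \ref{compact} is a form of the observation, exploited in \cite{B05}, that two high modes resonate through a smooth background only if they coincide; see also \cite{Tr} for the monodromy of linear Schr\"odinger equations.

\section{The bifurcation step}

\subsection{Some notations and the periodic problem}
Put $\kappa=(L/2\pi)^2$ and $u(t,x)=e^{-\ii\lambda t/\kappa}v(t/\kappa,x/\sqrt\kappa)$. Then \eqref{nls} becomes
\begin{equation}\label{eq}
\ii v_t+v_{xx}=g(|v|^2)v,\qquad g=\kappa f-\lambda,\qquad x\in\T=\R/2\pi\Z .
\end{equation}
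One of the two parameters, called $\eta$, will move along the arcs. The other, called $\xi$, will be fixed. We take $(\eta,\xi)=(\lambda,\kappa)$ for Theorems \ref{thmA} and \ref{thmB}, and $(\eta,\xi)=(\kappa,\lambda)$ for Theorem \ref{thmC}. We write $Y=(\eta,v)$ and $G(Y)=g(|v|^2)v$.

The nonlinearity is defined by functional calculus on the open set of $v\in X$ for which the spectrum of $v\bar v$ lies in a fixed complex neighborhood of $(0,\infty)$ to which $f$ extends. Solutions take values in this set. They are smooth in $(t,x)$ and depend analytically on the data and the parameters. We denote by $[\,\cdot\,]$ the mean in $x$ and by $\av{\cdot}$ the mean in $(t,x)$, and we put $(a,b)=\av{\re a\bar b}$. All functions of $x$ are even unless stated otherwise.

Given $q\in\mathbb N$, let
\[
T=2\pi q,\qquad\Lambda=q^{-1}\Z .
\]
For real valued $y\in X$, the solution with $v(0)=y$ is \emph{reversible}, that is, $v(-t)=\bar v(t)$. It is $T$-periodic if and only if
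\[
\Psi_q(\eta,\xi,y):=\im v(T/2)=0 .
\]
The linearized equation is
\begin{equation}\label{lin}
\ii w_t+w_{xx}=Vw+W\tilde w,\qquad-\ii\tilde w_t+\tilde w_{xx}=V\tilde w+\overline Ww,
\end{equation}
where $V=(\rho g)'$ and $W=g'v^2$ are evaluated at $\rho=|v|^2$. Real variations correspond to $\tilde w=\bar w$. Let $U(t)$ be the propagator of \eqref{lin} on $(L^2)^2$, and let $M=U(T)$. We call $\theta\in\mathbb C$ an \emph{exponent} if $e^{-\ii\theta T}$ is an eigenvalue of $M$. The set of exponents is $\Lambda$-periodic. When the solution is regarded as $kT$-periodic, this set is replaced by its sum with $k^{-1}\Lambda$.

The system \eqref{lin} preserves the Hermitian form $\mathcal B=\|w\|_{L^2}^2-\|\tilde w\|_{L^2}^2$, and it has the two symmetries
\begin{equation}\label{sym}
(w,\tilde w)(t)\mapsto(\tilde w,w)(-t),\qquad(w,\tilde w)(t)\mapsto\overline{(w,\tilde w)(-t)} .
\end{equation}
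With $V^\circ=V-[V]$, we define
\begin{equation}\label{cd}
c=\av V,\qquad d=\tfrac14\av{(V^\circ)^2}-\tfrac12\av{|W|^2},\qquad\beta=\av{(\rho^2g')''}.
\end{equation}
Off the zero set of $\Psi_q$, the mean in $c$ is taken over $0\le t\le T/2$.

\begin{lem}\label{compact}
Let $U_0(t)$ be the propagator of \eqref{lin} with $V$ replaced by $[V]$ and $W$ by $0$. Then $U(t)-U_0(t)$ is compact on $X^2$ and on $(L^2)^2$.
\end{lem}
\begin{proof}
See Section \ref{sec:tech}.
\end{proof}

It follows that $M-\mathrm{diag}(e^{-\ii cT},e^{\ii cT})$ is compact and that
\[
D_y\Psi_q=-\sin(cT/2)\,e^{\ii\pi q\partial_x^2}+\text{compact}.
\]
So $D_{(\eta,y)}\Psi_q$ is Fredholm of index one when $c\notin\Lambda$. An operator which is Fredholm of the same index on $X$ and on $L^2$ has the same kernel in both spaces, since $X$ is dense in $L^2$. We use this fact without further comment.

\begin{defn}
A zero of $\Psi_q$ is \emph{regular} if
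\begin{itemize}
\item[(R1)] $6c\notin\Lambda$, $d\ne0$ and $\beta\ne0$;
\item[(R2)] neither $c$ nor $2c$ is an exponent;
\item[(R3)] $D_{(\eta,y)}(\Psi_q,c)$ is an isomorphism.
\end{itemize}
\end{defn}

By (R3), near a regular zero the zero set is an analytic surface with coordinates $(c,\xi)$.

\subsection{The Floquet exponents}
Put $\psi_m(t)=m^2t+\int_0^t[V]$.

\begin{lem}\label{floquet}
Consider a real analytic family of zeros of $\Psi_q$, depending on $p$ near $p_0\in\R^2$. Suppose that, at $p_0$, we have $2c\notin\Lambda$, $d\neq0$, and $c$ is not an exponent. Then there are a complex polydisc $\mathcal P$ centered at $p_0$, an integer $m_0$, holomorphic functions $\nu_m\ne0$ $(m\ge m_0)$ on $\mathcal P$, and a monic polynomial $Q(z,p)$ with holomorphic coefficients, with the following properties.
\begin{itemize}
\item[(1)] $\nu_m=d\,m^{-2}+O(m^{-4})$ uniformly on $\mathcal P$, together with the first derivatives.
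\item[(2)] $\theta$ is an exponent if and only if $\theta\in\pm(c+\nu_m)+\Lambda$ for some $m\ge m_0$, or $Q(e^{-\ii\theta T},p)=0$. The eigenvalues of the first kind are simple. The exponents of the second kind stay at a positive distance from $\pm c+\Lambda$.
\item[(3)] For real $p$ the number $\nu_m$ is real. The Floquet solution with exponent $c+\nu_m$ can be chosen to have real initial data and to equal $(e^{-\ii\psi_m}\cos mx,0)+O(1/m)$ in $L^4_{t,x}$ on bounded time intervals.
\end{itemize}
\end{lem}
\begin{proof}
See Section \ref{sec:floquet}.
\end{proof}

We may increase $m_0$ by moving finitely many eigenvalues into $Q$. Since $\nu_m\ne0$, the number $c$ is not an exponent anywhere in $\mathcal P$. Also, (R1) and (R2) put $e^{-2\ii cT}$ in the resolvent set of $M$. Hence regularity is an open condition.

A \emph{patch} is an open set of regular zeros, parametrized by a rectangle $I\times J\ni(c,\xi)$ which is relatively compact in such a polydisc. Its \emph{arcs} are the segments $I\times\{\xi_0\}$.

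\begin{defn}
Let $j\in\{0,1,2\}$ and $\theta\in\Q\setminus\Lambda$. The pair $(j,\theta)$ is \emph{persistent} on an arc, or on a patch, if $jc+\theta$ is an exponent at all of its points. An integer $k$ is \emph{admissible} for an arc if no pair with $\theta\in k^{-1}\Lambda$ is persistent on it.
\end{defn}

\begin{rem}\label{identity}
By Lemma \ref{floquet}(2), $jc+\theta$ is an exponent exactly where one of the countably many holomorphic functions
\begin{equation}\label{fns}
Q(e^{-\ii T(jc+\theta)},p),\qquad jc+\theta\mp(c+\nu_m)-\gamma\qquad(m\ge m_0,\ \gamma\in\Lambda)
\end{equation}
vanishes. If this happens on an open set of real $p$, one of these functions vanishes on all of $\mathcal P$. If it happens at uncountably many points of a connected analytic curve, one of them vanishes on the whole curve.
\end{rem}

\begin{lem}\label{primes}
Every arc has infinitely many admissible primes.
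\end{lem}
\begin{proof}
For a persistent pair, one of the functions \eqref{fns} vanishes on the arc. The polynomial $Q$, and each fixed $m$, account for finitely many classes $\theta+\Lambda$. For large $m$, differentiation in $c$ gives $j=\pm(1+\partial_c\nu_m)$, so that $j=1$, the sign is $+$, and $\theta\in\nu_m+\Lambda$. If this class lies in $k^{-1}\Lambda$, then
\[
(kq)^{-1}\le|\nu_m|\le Cm^{-2}.
\]
A nonzero class lies in $k^{-1}\Lambda$ for at most one prime $k$. Thus only $O(\sqrt K)$ primes $k\le K$ are not admissible, and this is $o(K/\ln K)$.
\end{proof}

\subsection{The new family of periodic solutions}
The new mode will be taken in
\[
\mathcal N=\{n\text{ prime}:\ \dist(n/\sqrt2,\Z)\ge1/4,\ \ \dist(n/\sqrt3,\Z)\ge1/4\}.
\]
By Lemma \ref{arith} below, $\mathcal N$ is infinite and there is $\delta_0>0$ such that
\begin{equation}\label{sep}
|m^{-2}-l\,n^{-2}|\ge\delta_0\,(m^{-3}+|l|\,n^{-3})
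\end{equation}
for all $n\in\mathcal N$, $m\ge1$ and $l\in\{-1,0,1,2,3\}$ with $(m,l)\ne(n,1)$.

Fix a patch $I\times J$, an arc $I\times\{\xi_0\}$, an admissible integer $k\ge5$, and a number $\theta_*\in I$ whose class in $\R/\Lambda$ has order exactly $k$. Put
\[
q_+=kq,\qquad T_+=kT,\qquad\Lambda_+=k^{-1}\Lambda=\Lambda+\Z\theta_* .
\]
For large $n$, the equation
\begin{equation}\label{Cn}
c+\nu_n(c,\xi)=\theta_*
\end{equation}
defines an analytic curve $C_n=\{c=\chi_n(\xi),\ \xi\in J\}$, with $\chi_n-\theta_*=O(n^{-2})$ and $\chi_n'=O(n^{-2})$. Let $c_n=\chi_n(\xi_0)$, and let $\beta_*$ be the value of $\beta$ at $(\theta_*,\xi_0)$.

\begin{prop}\label{bif}
For all large $n\in\mathcal N$ there is an analytic family $Y(a,\xi)$ of zeros of $\Psi_{q_+}$, defined near $(0,\xi_0)$, with the following properties.
\begin{itemize}
\item[(1)] $Y(0,\cdot)$ parametrizes $C_n$, and (R1), (R2) hold at $Y(0,\xi_0)$ for the period $T_+$.
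\item[(2)] Along $\xi=\xi_0$ we have
\[
c=c_n+c^{(2)}a^2+O(a^3),\qquad d=d|_{a=0}+d^{(2)}a^2+O(a^3).
\]
As $n\to\infty$, $c^{(2)}\to\beta_*/8$ and $d^{(2)}$ stays bounded.
\item[(3)] For small $a\ne0$, the zero $Y(a,\xi_0)$ is regular, and its expansion in the functions $e^{-\ii\gamma t}$ has a nonzero coefficient with $\gamma\in\theta_*+\Lambda$.
\item[(4)] If $\eta=\lambda$ and $\lambda$ is constant on the given arc, then $\lambda$ is not constant along $a\mapsto Y(a,\xi_0)$.
\end{itemize}
\end{prop}

\begin{proof}
Unless stated otherwise, coefficients are evaluated at the point $(c_n,\xi_0)$, and limits are taken as $n\to\infty$.

\medskip\noindent\textbf{Step 1. Absence of other resonances.}
Let $j\in\{0,1,2\}$ and $\theta\in\Lambda_+$. We claim that, for large $n$,
\begin{equation}\label{nores}
\text{$jc_n+\theta$ is an exponent only if $j=0$ and $\theta\in\{0,\pm\theta_*\}+\Lambda$.}
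\end{equation}
Modulo $\Lambda$ there are finitely many pairs to consider, and we may discard $j=0$, $\theta\in\Lambda$.

\textbf{Case 1.} $j\theta_*+\theta\notin\pm\theta_*+\Lambda$.
Only finitely many of the functions \eqref{fns} can vanish for $c$ near $\theta_*$. None of them vanishes on the whole arc: this follows from admissibility if $\theta\notin\Lambda$, and from (R2) if $\theta\in\Lambda$. Since $c_n\to\theta_*$ and $c_n\ne\theta_*$, none of them vanishes at $c_n$ for large $n$.

\textbf{Case 2.} $j\theta_*+\theta\in\pm\theta_*+\Lambda$.
By \eqref{Cn}, $jc_n+\theta\in\pm(c_n+l\nu_n)+\Lambda$ with $l=1\mp j$. By Lemma \ref{floquet}(2), this is an exponent only if $\nu_m=l\nu_n$ for some $m$, and $m$ must tend to infinity with $n$. Then
\[
d\,(m^{-2}-l\,n^{-2})=O(m^{-4}+|l|\,n^{-4}).
\]
By \eqref{sep} we get $(m,l)=(n,1)$, hence $j=0$. This proves \eqref{nores}.

Since $c_n=\theta_*-\nu_n$ with $0\neq\nu_n\to0$, we also have $6c_n\notin\Lambda_+$. So (R1) and (R2) hold at $(c_n,\xi_0)$ for the period $T_+$.

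\medskip\noindent\textbf{Step 2. The kernel.}
For $Z=(\dot\eta,z)$ put
\[
\mathcal LZ=-\ii z_t-z_{xx}+DG[Z].
\]
The kernel of $D_{(\eta,y)}\Psi_{q_+}$ consists of the reversible $T_+$-periodic solutions of $\mathcal LZ=0$. We decompose a $T_+$-periodic pair $(z,\bar z)$ into eigenfunctions of the shift by $T$. The component with eigenvalue $e^{-\ii\iota\theta_*T}$, $\iota\in\Z/k\Z$, is said to have \emph{charge} $\iota$, and $\dot\eta$ has charge $0$. The operator $\mathcal L$ preserves charges. The sum of the components of charges $\pm\iota$ of a reversible function is reversible. A multilinear expression with $T$-periodic coefficients has mean zero unless the charges add up to zero.

By (R3), the charge $0$ part of the kernel is spanned by the tangent $\tau=\partial_cY$ to the arc, for which $\av{DV[\tau]}=1$. By \eqref{nores}, the only other charges are $\pm1$. Let $(w_1,w_2)$ be the Floquet solution of Lemma \ref{floquet}(3) with $m=n$. As the eigenvalue is simple, the real solutions with charges $\pm1$ are $\alpha w_1+\bar\alpha\bar w_2$, $\alpha\in\mathbb C$. They are reversible only for real $\alpha$, because $w_1(0)\ne w_2(0)$. Hence the kernel is spanned by $\tau$ and
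\begin{equation}\label{w}
w=w_1+\bar w_2=e^{-\ii\psi_n}\cos nx+o(1)\quad\text{in }L^4([0,T_+]\times\T),
\end{equation}
where $w$ stands also for $(0,w)$. In particular,
\begin{equation}\label{weak}
|w|^2\rightharpoonup\tfrac12,\qquad w^2\rightharpoonup0\qquad\text{weakly in }L^2([0,T_+]\times\T).
\end{equation}

\medskip\noindent\textbf{Step 3. The reduced equation.}
The cokernel has dimension one. Put $\ell(\varphi)=\int_\T\varphi\,w(T_+/2)\,dx$; the function $w(T_+/2)$ is real and nonzero. Suppose that $\mathcal L(\dot\eta,z)=S$, where $z(0)$ is real and $S$ is reversible and $T_+$-periodic. Multiply by $\bar w$ and integrate the real part over $[0,T_+/2]\times\T$. Since $\mathcal Lw=0$ and $(\partial_\eta G,w)=0$, we obtain
\begin{equation}\label{green}
\ell\big(\im z(T_+/2)\big)=\pi T_+\,(S,w).
\end{equation}
Thus $\ell$ spans the cokernel.

The Lyapunov--Schmidt reduction gives an analytic three dimensional manifold, containing the patch near $(c_n,\xi_0)$, on which the zeros of $\Psi_{q_+}$ are those of $F=\ell\circ\Psi_{q_+}$. Choose coordinates $(s,a,\xi)$ on it such that the patch is $\{a=0\}$, $s=c$ on the patch, and $\partial_a=w$ at the base point. Then $F=aF_1$ with $F_1$ analytic, and $F_1=0$ at the base point. By \eqref{green}, the Hessian of $F$ in the direction $Z=\dot s\tau+\dot aw$ is a nonzero multiple of
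\[
(D^2G[Z,Z],w)=2\dot s\dot a\,(D^2G[\tau,w],w).
\]
The other terms vanish because the charges $\pm1$ and $\pm3$ are not zero. For any $Z$ we have
\begin{equation}\label{cubic}
(D^2G[Z,w],w)=\big\langle DV[Z]\,|w|^2+\re\big(DW[Z]\,\bar w^2\big)\big\rangle .
\end{equation}
By \eqref{weak}, $(D^2G[\tau,w],w)\to1/2$. Hence $\partial_sF_1\ne0$ and $\partial_aF_1=0$ at the base point.

The equation $F_1=0$ therefore defines an analytic family $Y(a,\xi)$ with $\partial_aY(0,\xi_0)=w$. On $C_n$ the kernel has dimension at least two, so $F_1$ vanishes there. This proves (1). For small $a\ne0$ we have $\partial_sF=a\,\partial_sF_1\ne0$, so $D_{(\eta,y)}\Psi_{q_+}$ is onto at $Y(a,\xi_0)$, and its kernel is spanned by $\partial_aY$.

\medskip\noindent\textbf{Step 4. The second order term.}
Write $Y(a,\xi_0)=Y_0+aw+a^2Y_2+a^3Y_3+\cdots$. Then
\begin{equation}\label{Y23}
\mathcal LY_2=-\tfrac12D^2G[w,w],\qquad
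\mathcal LY_3=-D^2G[Y_2,w]-\tfrac16D^3G[w,w,w].
\end{equation}
The first right hand side has charges $0,\pm2$. The remaining components of $Y_2$ add up to a multiple of $w$, which we remove by a substitution $a\mapsto a+\mathrm{const}\cdot a^2$. We then write
\[
Y_2=Z_n+\sigma_n\tau,\qquad\av{DV[Z_n]}=0 .
\]
We claim that $Z_n\to Z_\infty$ in $\R\times C([0,T_+];L^2)$, where $Z_\infty$ is the unique reversible $T$-periodic solution, at the point $(\theta_*,\xi_0)$, of
\begin{equation}\label{Zinf}
\mathcal LZ_\infty=-\tfrac12G_{v\bar v},\qquad\av{DV[Z_\infty]}=0 .
\end{equation}

Indeed, by \eqref{w}, $D^2G[w,w]-G_{v\bar v}$ is the sum of a term which is $o(1)$ in $L^2_{t,x}$ and of finitely many terms
\[
B(t,x)\,e^{\ii(j_1nx-j_2n^2t)},\qquad j_1,j_2\in\{0,\pm2\},\quad(j_1,j_2)\ne(0,0),
\]
with $B$ smooth uniformly in $n$. Since $j_1^2\ne j_2$, an integration by parts in time, for each Fourier mode of $B$, shows that the free Duhamel integrals of these terms tend to zero in $C_tL^2$. The same holds for their conjugates and their shifts by multiples of $T$, hence for each charge component. By Gronwall's inequality, for each of the charges $0,\pm2$, the solution with zero initial data converges in $C_tL^2$. The limit is the solution with source $-\frac12G_{v\bar v}$ for the charge $0$, and it is zero for the charges $\pm2$. The initial data of the components of $Z_n$ are recovered from these solutions by inverting $D_{(\eta,y)}(\Psi_q,c)$ and $M-e^{\mp2\ii\theta_*T}$ respectively. By (R1)--(R3) and \eqref{sym}, these operators are invertible on $L^2$ at $(\theta_*,\xi_0)$, and they depend continuously on $c$. The claim follows.

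\medskip\noindent\textbf{Step 5. The twist.}
The second right hand side in \eqref{Y23} is orthogonal to $w$. By \eqref{cubic}, \eqref{weak} and Step 4,
\[
(D^2G[Y_2,w],w)=\sigma_n\big(\tfrac12+o(1)\big)+o(1).
\]
Next, $V_{v\bar v}=W_{vv}=(\rho^2g')''$, and the mean of $\cos^4$ is $3/8$. Terms containing a nonzero power of $e^{\ii\psi_n}$ tend to zero, so that
\[
(D^3G[w,w,w],w)=\big\langle D^2V[w,w]\,|w|^2+\re\big(D^2W[w,w]\,\bar w^2\big)\big\rangle\to(2+1)\cdot\tfrac38\beta_* .
\]
Therefore $\sigma_n\to-3\beta_*/8$. The terms of $c$ and $d$ which are linear in $a$ vanish, because $w$ has charges $\pm1$. Moreover,
\[
c^{(2)}=\av{DV[Y_2]}+\tfrac12\av{D^2V[w,w]}\to-\tfrac38\beta_*+\tfrac12\beta_*=\tfrac18\beta_* .
\]
The coefficient $d^{(2)}$ is bounded, since $Y_2$ and $w$ are bounded in $L^2$. This proves (2).

For small $a\ne0$ we get $\partial_ac\ne0$, which gives (R3) by Step 3. Conditions (R1) and (R2) persist from $a=0$ by Lemma \ref{floquet}. The charge $1$ component of $v$ is $aw_1+O(a^2)\neq0$. This proves (3).

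Finally, under the hypothesis of (4) we have $\tau=(0,\tau_v)$. Let $\lambda_\infty$ be the $\lambda$-component of $Z_\infty$. Pair \eqref{Zinf} with $\tau_v$, and use $\mathcal L\tau=0$, $\partial_\lambda G=-v$ and $G_{v\bar v}=V_\rho v$. This gives
\[
\lambda_\infty\,(v,\tau_v)=\tfrac12(V_\rho v,\tau_v)=\tfrac14\av{DV[\tau]}=\tfrac14 .
\]
So $\lambda_\infty\ne0$, and the $\lambda$-component of $Y_2$ is nonzero for large $n$.
\end{proof}

By a \emph{new patch} we mean a sufficiently small patch around $Y(a,\xi_0)$, with $a\ne0$ small.

\subsection{The plane waves}\label{sec:plane}
If $g(\rho)=0$, the constant $v=\sqrt\rho$ is a zero of $\Psi_1$. With $b=\rho g'(\rho)$ we have
\[
V=W=c=b,\qquad d=-b^2/2,\qquad\beta=\kappa(\rho^2f')''.
\]
The system \eqref{lin} splits into $2\times2$ blocks, and its exponents are
\begin{equation}\label{bog}
\pm\omega_m+\Z,\qquad\omega_m=m\sqrt{m^2+2b},\qquad m\ge0 .
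\end{equation}
Suppose that $b$ is transcendental and $\theta\in\Q$. Then $(jb+\theta)^2=m^4+2bm^2$ forces $j=m=\theta=0$. Hence (R2) holds, and no pair is persistent on an arc of constant solutions.

For such $b$, only the mode $m=0$ contributes to the kernel of $D_{(\eta,y)}\Psi_1$. This kernel consists of the constant variations along which $g(\rho)=0$. So (R3) holds if $(\eta,\rho)\mapsto(g,b)$ has nonzero Jacobian. For $\eta=\lambda$ this means $(\rho f')'\ne0$, which holds off a discrete set by \eqref{H1}. For $\eta=\kappa$ it holds wherever $f\ne0$ and $(\rho f'/f)'\ne0$.

We conclude that there are patches of constant solutions in the following places.
\begin{itemize}
\item For $\eta=\lambda$: at any prescribed $\kappa_0$, with $\rho$ arbitrarily near $\rho_0$.
\item For $\eta=\kappa$, under the hypothesis of Theorem \ref{thmC}: with $(\kappa,\rho)$ arbitrarily near $(\kappa_0,\rho_0)$ and with $\xi_0=\lambda$ rational. Here one first fixes a rational $\lambda\ne0$, and then varies $\rho$ and $\kappa=\lambda/f(\rho)$ to make $b=\lambda\rho f'/f$ transcendental.
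\end{itemize}
Every integer $k$ is admissible for the arcs of these patches.

\subsection{The nondegeneracy of the new family}
This subsection is needed only for Theorem \ref{thmB}, so $(\eta,\xi)=(\lambda,\kappa)$. A patch is \emph{nondegenerate} if no pair is persistent on it and $\partial_\kappa d\not\equiv0$ in the coordinates $(c,\kappa)$. By Remark \ref{identity}, a patch which overlaps a nondegenerate patch is nondegenerate.

\begin{lem}\label{exc}
There is a countable set $E$ such that, if $\kappa_0\notin E$, then on the arc $\kappa=\kappa_0$ of any nondegenerate patch no pair is persistent and $\partial_\kappa d\not\equiv0$.
\end{lem}
\begin{proof}
For each $q$, the regular zeros form a separable metric space, so they are covered by countably many patches. On each nondegenerate patch of this cover, consider $\partial_\kappa d$ and the functions \eqref{fns} with $j\in\{0,1,2\}$, $\theta\in\Q\setminus\Lambda$. These are countably many nonzero analytic functions. Each of them vanishes identically on at most countably many arcs. Let $E$ be the set of all the corresponding values of $\kappa$. An arc of any nondegenerate patch overlaps an arc of a nondegenerate patch of the cover, and the assertion follows from Remark \ref{identity}.
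\end{proof}

\begin{lem}\label{propag}
Let $I\times J$ be a nondegenerate patch and $\kappa_0\in J\setminus E$. There is an open interval $I'\subset I$ such that, whenever $\theta_*\in I'$ has order $k\ge5$ and $n\in\mathcal N$ is large, the new patches are nondegenerate.
\end{lem}
\begin{proof}
See Section \ref{sec:propag}.
\end{proof}

A patch of constant solutions is degenerate, since $d=-c^2/2$ on it. One bifurcation removes this degeneracy.

\begin{lem}\label{first}
Assume \eqref{H2}, and let $I\times J$ be a patch of constant solutions with $q=1$. Whenever $\theta_*\in I$ has order $k\ge5$ and $n\in\mathcal N$ is large, the new patches are nondegenerate.
\end{lem}
\begin{proof}
See Section \ref{sec:first}.
\end{proof}

\section{Iteration and Convergence}

Fix $\xi_0$. At the $s$-th step we have an arc $\mathcal A_s$ of zeros of $\Psi_{q_s}$ with $\xi=\xi_0$, and we write $\Lambda_s=q_s^{-1}\Z$. We start with $q_0=1$ and with an arc $\mathcal A_0$ of constant solutions from Section \ref{sec:plane}. Distances between solutions are measured by $|\eta-\eta'|+\sup_t\|v(t)-v'(t)\|$.

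\begin{lem}\label{iter}
For infinitely many primes $k$ there are $\theta_s$, of order $k$ in $\R/\Lambda_s$, and $Y_s\in\mathcal A_s$ with the following property. For every $\epsilon_s>0$ there is an arc $\mathcal A_{s+1}$, with $q_{s+1}=kq_s$, such that:
\begin{itemize}
\item[(1)] $\mathcal A_{s+1}$ lies within distance $\epsilon_s$ of $Y_s$;
\item[(2)] each solution in $\mathcal A_{s+1}$ has a nonzero Fourier coefficient with frequency in $\theta_s+\Lambda_s$;
\item[(3)] if $\eta=\lambda$, then $\lambda$ is nonconstant on at least one of $\mathcal A_s$, $\mathcal A_{s+1}$.
\end{itemize}
Suppose moreover that \eqref{H2} holds, that $\xi_0=\kappa_0\notin E$, and that either $s=0$ or $\mathcal A_s$ lies in a nondegenerate patch. Then the same is true for all sufficiently large integers $k$, and $\mathcal A_{s+1}$ can be taken in a nondegenerate patch.
\end{lem}
\begin{proof}
An interval of length $\delta$ contains at least $\delta q_s\varphi(k)-2^{\omega(k)}$ numbers $P/(kq_s)$ with $P$ coprime to $k$. Here $\varphi$ is Euler's function and $\omega(k)$ is the number of prime factors of $k$. This bound is positive for large $k$, and these numbers have order $k$ in $\R/\Lambda_s$.

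Take a large admissible prime $k$ (Lemma \ref{primes}) and such a number $\theta_s\in I$. Let $Y_s$ be the point $c=\theta_s$ of $\mathcal A_s$. Apply Proposition \ref{bif} with $\theta_*=\theta_s$, choosing first $n$ large and then $a\ne0$ small. A short arc through $Y(a,\xi_0)$ satisfies (1)--(3).

Under the additional hypotheses every $k$ is admissible, by Section \ref{sec:plane} or by Lemma \ref{exc}. We then use Lemma \ref{first} if $s=0$, and Lemma \ref{propag}, with $\theta_s\in I'$, if $s>0$.
\end{proof}

We now pass to the limit. Apply Lemma \ref{iter} repeatedly, with $\epsilon_s\le\epsilon_{s-1}/2$. All the later points $Y_{s'}$ lie within $2\epsilon_s$ of $Y_s$. Since $\epsilon_s$ is chosen after $Y_s$, we can arrange the following.
\begin{itemize}
\item[(a)] All the $Y_s$ stay as near to the chosen plane wave as we wish.
\item[(b)] For $s\ge1$, the nonzero Fourier coefficient of $Y_s$ given by Lemma \ref{iter}(2) has modulus larger than $3\epsilon_s$.
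\item[(c)] Let $\eta=\lambda$, and fix an enumeration of $\Q$. Whenever $\lambda$ is nonconstant on $\mathcal A_s$, we shorten this arc, before choosing $Y_s$, so that $\lambda$ avoids the first $s$ rationals. We then take $3\epsilon_s$ smaller than the distance from $\lambda(Y_s)$ to these rationals.
\end{itemize}
The sequence $Y_s$ converges uniformly on $\R$ to some $(\eta,v)$. The function $v$ is limit periodic, and it solves \eqref{eq}, as one sees from Duhamel's formula. If $\eta=\lambda$, then (c) applies for infinitely many $s$, so the limit $\lambda$ is irrational.

Let $\Gamma=\bigcup_s\Lambda_s$, and let $\Gamma'\subset\Gamma$ be the frequency module of $v$. By (b), $\Gamma'$ meets $\theta_s+\Lambda_s$ for every $s$. Since $\Lambda_{s+1}=\Lambda_s+\Z\theta_s$, induction gives $\Gamma'+\Z=\Gamma$. Now $\Gamma'\cap\Z=N\Z$ for some $N\ge1$, so $N\Gamma\subset\Gamma'$. The group $\Gamma/N\Gamma$ is locally cyclic and of finite exponent, hence cyclic. Thus $\Gamma'=N'\Gamma$ for some integer $N'\geq1$, and $\Gamma'\cong\Gamma$.

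By (a), the mean of $v$ is not zero. So the frequency module of $e^{-\ii\lambda t}v$ is $\Z\lambda+\Gamma'$. For irrational $\lambda$ this group is isomorphic to $\Z\oplus\Gamma$, and the orbit closure is $\T\times\Sigma_\Gamma$. For rational $\lambda$ it is a non-cyclic subgroup of $\Q$, and the orbit closure is a solenoid.

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\eta=\lambda$ and $\kappa_0=(L/2\pi)^2$. We run the construction along a binary tree. At each node we use two different primes, neither of which has been used at any node treated before. A branch with set of primes $S$ gives a solution of type $\Gamma_S$, where $\Gamma_S$ is generated by the numbers $1/k$, $k\in S$. Two different branches give infinite sets with finite intersection.

Isomorphic subgroups of $\Q$ are rational multiples of each other, so the groups $\Gamma_S$ are pairwise non-isomorphic. The same holds for the groups $\Z\oplus\Gamma_S$, because $\Gamma_S$ is the set of their elements which are divisible by infinitely many integers. Hence the orbit closures are pairwise non-homeomorphic.
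\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $(L/2\pi)^2\notin E$. After multiplication by a rational number, the given group has the form $\bigcup_iN_i^{-1}\Z$, with $N_0=1$, $N_i\mid N_{i+1}$ and $N_i\to\infty$. By the second part of Lemma \ref{iter}, we can take for $(q_s)$ a subsequence of $(N_i)$. Then $\bigcup_s\Lambda_s$ is the given group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $\eta=\kappa$, and start from an arc of constant solutions with $\lambda$ rational and $\kappa$ near any prescribed $\kappa_0$. The limit $\kappa$ is as near to $\kappa_0$ as we wish. Since $\lambda$ is rational, $e^{-\ii\lambda t}v$ is limit periodic, and its orbit closure is a solenoid.
\end{proof}

\section{Appendix}

\subsection{Technical Lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{compact}]
Write $U=U_0\widetilde U$. Then $\widetilde U'=A(t)\widetilde U$, where $A(t)$ is the conjugate by $U_0(t)$ of a matrix of multiplication operators with entries $\mp\ii V^\circ$, $-\ii W$, $\ii\overline W$. With $B(t)=\int_0^tA$, an integration by parts gives
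\[
\widetilde U(t)-\mathrm{Id}=B(t)\widetilde U(t)-\int_0^tB(s)A(s)\widetilde U(s)\,ds .
\]
As $B$ is Lipschitz in norm, it suffices to show that each $B(t)$ is compact.

We may drop the evenness condition and approximate $V^\circ$ and $W$ by trigonometric polynomials in $x$. A harmonic $e^{\ii kx}$ then contributes a weighted shift of the Fourier coefficients. Its weights have the form
\[
\int_0^t\alpha(s)e^{\pm\ii((m+k)^2-m^2)s}\,ds\quad(k\ne0)\qquad\text{or}\qquad\int_0^t\alpha(s)e^{\pm\ii((m+k)^2+m^2)s}\,ds ,
\]
with $\alpha$ continuous. They tend to zero as $|m|\to\infty$, so the shift is compact on both spaces.
\end{proof}

\begin{lem}\label{arith}
The set $\mathcal N$ is infinite, and \eqref{sep} holds.
\end{lem}
\begin{proof}
By Vinogradov's theorem \cite{Vi}, $\alpha n$ is equidistributed modulo one along the primes for each irrational $\alpha$. By Weyl's criterion, $(n/\sqrt2,n/\sqrt3)$ is equidistributed in $\R^2/\Z^2$ along the primes. So $\mathcal N$ is infinite.

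For $l\le0$ the inequality \eqref{sep} is clear. For $l\ge1$ put $m'=n/\sqrt l$. Then $m'\ge1$ and $|m-m'|\ge1/4$, whence $|m^{-2}-(m')^{-2}|\ge\mathrm{const}\cdot\min(m,m')^{-3}$.
\end{proof}

\subsection{Proof of Lemma \ref{floquet}}\label{sec:floquet}
The coefficients $V,W,\overline W$ extend holomorphically in $p$ to uniformly smooth functions. We keep the same symbols for the extensions. Periodicity, evenness in $x$ and the first symmetry in \eqref{sym} persist by analytic continuation.

\medskip\noindent\textbf{Step 1. Approximate Floquet solutions.}
Put $h=1/m$ and substitute $(w,\tilde w)=e^{\ii(mx-\psi_m-\nu t)}(A,B)$ in \eqref{lin}, with $A,B$ periodic in $(t,x)$ but not necessarily even. We get
\begin{align}
2\ii A_x&=h\big((-\ii\partial_t-\partial_x^2+V^\circ-\nu)A+WB\big),\label{wA}\\
2B&=2\ii hB_x-h^2\big((\ii\partial_t-\partial_x^2+V+[V]+\nu)B+\overline WA\big).\label{wB}
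\end{align}
We look for formal series
\[
A=1+\sum_{i\ge1}A_ih^i,\qquad B=\sum_{i\ge2}B_ih^i,\qquad\nu=\sum_{i\ge1}\nu^{(i)}h^i,\qquad\av{A_i}=0 .
\]
Equation \eqref{wB} gives $B_i$ in terms of earlier coefficients. The mean in $x$ of the coefficient of $h^{i+1}$ in \eqref{wA} has the form
\[
\ii\partial_t[A_i]+\nu^{(i)}=\text{a known $T$-periodic function},
\]
and this determines $\nu^{(i)}$ and $[A_i]$. The rest of that coefficient determines $A_{i+1}-[A_{i+1}]$. So there is a unique formal solution. The system is invariant under $(x,h)\mapsto(-x,-h)$, hence $\nu$ is even in $h$.

The first terms satisfy
\[
2\ii A_{1,x}=V^\circ,\qquad2\ii A_{2,x}=(-\ii\partial_t-\partial_x^2+V^\circ)A_1,\qquad B_2=-\overline W/2 ,
\]
and $\nu^{(2)}=\av{V^\circ A_2}+\av{WB_2}$. Integrating by parts, we find
\[
\av{V^\circ A_2}=-\av{A_1(-\ii A_{1,t}-A_{1,xx}+2\ii A_{1,x}A_1)}=-\av{A_{1,x}^2}=\tfrac14\av{(V^\circ)^2}.
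\]
Thus $\nu^{(2)}=d$.

Truncate the series at order $h^{12}$ and take the even part in $x$. This gives a solution of \eqref{lin} up to an error $O(m^{-10})$. Let $e_m^+$ be its initial value, and let $e_m^-$ be the same vector with the components exchanged. Since $m^2T\in2\pi\Z$, Duhamel's formula and \eqref{sym} give
\[
e_m^+=(\cos mx,0)+O(1/m),\qquad Me_m^\pm=z_m^{\pm1}e_m^\pm+O(m^{-10}),
\]
where $z_m=\exp\big(-\ii T(c+dm^{-2}+O(m^{-4}))\big)$ is holomorphic in $p$.

\medskip\noindent\textbf{Step 2. A factorization.}
Fix $m_1$ large. The vectors $e_m^\pm$ $(m\ge m_1)$, together with $(\cos mx,0)$ and $(0,\cos mx)$ $(m<m_1)$, form a Riesz basis, because they differ from an orthogonal basis by a small Hilbert--Schmidt operator. We use this basis from now on. Let $M_0$ be the diagonal operator with entries $z_m^{\pm1}$ for $m\ge m_1$ and $0$ for $m<m_1$. The columns of $R=M-M_0$ are $O(m^{-10})$.

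Put $z_\infty=e^{-\ii cT}$ and $D_m=\{z:|z-z_m|<m^{-4}\}$. As $d\ne0$, the closed discs $\overline D_m$ are disjoint and do not contain $z_\infty$. As $2c\notin\Lambda$, the numbers $z_m^{-1}$ stay away from $z_\infty$. Let $z$ be near $z_\infty$ and outside all the $D_m$. Define $K(z,p)=R(M_0-z)^{-1}$ column by column. Its columns are $O(m^{-6})$, so it is compact, and
\begin{equation}\label{fact}
M-z=(\mathrm{Id}+K(z,p))(M_0-z).
\end{equation}
Let $K_0=K(z_\infty(p_0),p_0)$. At $p_0$ the operator $M$ preserves $\mathcal B$, and $|z_\infty|=1$. So a nonzero vector which is $\mathcal B$-orthogonal to the range of $M-z_\infty$ is an eigenvector with eigenvalue $z_\infty$. By hypothesis there is none, and this range is dense. By \eqref{fact}, the Fredholm operator $\mathrm{Id}+K_0$ is onto, hence invertible.

\medskip\noindent\textbf{Step 3. The spectrum near $z_\infty$.}
For $z\in\overline D_n$, define $K^{(n)}(z,p)$ in the same way, but with the column of $e_n^+$ replaced by zero. By dominated convergence, $K$ and $K^{(n)}$ tend to $K_0$ in the Hilbert--Schmidt norm as $(z,p)\to(z_\infty(p_0),p_0)$; note that $n\to\infty$ in the second case. Hence $\mathrm{Id}+K$ and $\mathrm{Id}+K^{(n)}$ have uniformly bounded inverses for $z$ in a small closed disc $\Delta$ centered at $z_\infty(p_0)$ and $p$ in a small polydisc $\mathcal P$.

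The distances $|z_m-z_\infty|$ decrease with gaps of order $m^{-3}$. So we can choose $\Delta$, a large $m_0$ and $\mathcal P$ such that $\overline D_m$ lies in the interior of $\Delta$ for $m\ge m_0$, and misses $\Delta$ otherwise. By \eqref{fact}, $M$ has no eigenvalue in $\Delta$ outside these discs, and $\partial\Delta$ lies in its resolvent set.

Let $n\ge m_0$, and let $M^{(n)}$ be $M$ with the column $Re_n^+$ deleted from $R$. On $\overline D_n$ we have
\[
M^{(n)}-z=(\mathrm{Id}+K^{(n)})(M_0-z).
\]
Thus the only spectrum of $M^{(n)}$ in $\overline D_n$ is the simple eigenvalue $z_n$, with eigenvector $e_n^+$, and its resolvent is $O(n^4)$ on $\partial D_n$. Since $M-M^{(n)}=O(n^{-10})$, the Riesz projections of the two operators for $D_n$ differ by $O(n^{-6})$. So $M$ has exactly one eigenvalue $e^{-\ii T(c+\nu_n)}$ in $D_n$. It is simple and holomorphic in $p$, and it has an eigenvector $e_n^++O(n^{-6})$. After shrinking $\mathcal P$, Cauchy's estimate gives (1).

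By \eqref{sym}, $M^{-1}$ is similar to $M$, which describes the spectrum in $\Delta^{-1}$. As $M-\mathrm{diag}(z_\infty,z_\infty^{-1})$ is compact, the spectrum outside $\Delta\cup\Delta^{-1}$ has a Riesz projection of finite rank, holomorphic in $p$. Let $Q$ be the characteristic polynomial of $M$ on its range. This proves (2).

For real $p$, the second symmetry in \eqref{sym} shows that $c+\bar\nu_n$ is an exponent too. By (1) and (2), $\nu_n$ is real. The same symmetry lets us replace the eigenvector by its real part, which is $(\cos nx,0)+O(1/n)$. By Gronwall's inequality, the resulting solution differs from the approximate one by $O(1/n)$ in $C_tL^2$. The same bound holds in $L^4_{t,x}$, by Duhamel's formula and Zygmund's inequality \cite{Zy}
\[
\|e^{\ii t\partial_x^2}\varphi\|_{L^4(\T^2)}\le C\|\varphi\|_{L^2(\T)} .
\]
This proves (3).\qed

\subsection{Proof of Lemma \ref{propag}}\label{sec:propag}
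By Lemma \ref{exc}, we may shrink the patch around a point of the arc so that $|\partial_\kappa d|\ge\delta>0$ on it. We then take $m_0$ large in terms of $\delta$.

Off the zero set of a nonzero analytic function, the distinct roots of $Q$ are locally of the form $e^{-\ii T\phi_i}$ with $\phi_i$ analytic. Hence there is a rectangle $I'\times J'\subset I\times J$, where $J'$ need not contain $\kappa_0$, on which the $\phi_i$ are defined and each function $\Phi=\phi_i-jc$, $j\in\{0,1,2\}$, is of one of three kinds:
\begin{itemize}
\item $\Phi$ is constant;
\item $|\partial_\kappa\Phi|$ is bounded away from zero;
\item $\partial_\kappa\Phi\equiv0$ and $\partial_c\Phi$ does not vanish.
\end{itemize}
Let $\theta_*\in I'$ and let $n$ be large. The slope $\chi_n'=-\partial_\kappa\nu_n/(1+\partial_c\nu_n)$ is $O(n^{-2})$ and does not vanish. So the functions of the second and third kinds are not constant along $C_n\cap(I'\times J')$. Also, the derivative $d'$ of $d$ along $C_n$ satisfies $|d'|\ge\delta/2$.

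By Proposition \ref{bif}(2), the Jacobian of $(c,d)$ with respect to $(a,\kappa)$ at $\kappa=\kappa_0$ is
\[
2a\,\big(c^{(2)}d'-d^{(2)}\chi_n'\big)+O(a^2).
\]
It is nonzero for large $n$ and small $a\neq0$. Hence $\partial_\kappa d\not\equiv0$ on the new patches.

Suppose now that a pair $(j,\theta)$, with $\theta\in\Q\setminus\Lambda_+$, is persistent on a new patch. By Proposition \ref{bif}(1), Lemma \ref{floquet} applies to the family $Y(a,\kappa)$ at $(0,\kappa_0)$. By Remark \ref{identity}, $jc+\theta$ is then an exponent for the period $T_+$ at all points of $C_n$ near $\kappa_0$. Apply Remark \ref{identity} again, on the old patch. We find $\theta'\in\theta+\Lambda_+$ such that one of the functions \eqref{fns} attached to $(j,\theta')$ vanishes on all of $C_n$.

\textbf{Case 1.} \emph{It is the function involving $Q$.}
Then some $\Phi=\phi_i-jc$ is constant along $C_n\cap(I'\times J')$, with value in $\theta'+\Lambda$. So $\Phi$ is of the first kind, and $(j,\theta')$ is persistent on the old patch. This is a contradiction.

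\textbf{Case 2.} \emph{It is one of the functions involving $\nu_m$.}
By \eqref{Cn}, $\nu_m-l\nu_n$ is constant along $C_n$, where $l=1\mp j$. Differentiating along $C_n$, we get
\[
d'\,(m^{-2}-l\,n^{-2})=O(m^{-4}+|l|\,n^{-4}).
\]
By \eqref{sep} and the choice of $m_0$, we have $(m,l)=(n,1)$. Then $j=0$ and $\theta'\in\pm\theta_*+\Lambda\subset\Lambda_+$, again a contradiction.\qed

\subsection{Proof of Lemma \ref{first}}\label{sec:first}
Write $\theta_*=P/k$ with $P$ coprime to $k$. By \eqref{bog}, the curve $C_n$ is the line $\omega_n=n^2+\theta_*$, that is,
\[
c=b_n:=\theta_*+\theta_*^2/(2n^2)\in\Q .
\]

\medskip\noindent\textbf{Step 1. The rational exponents on $C_n$.}
We claim that $\omega_m\notin\Q$ for $m\ne0,n$, if the prime $n$ is large. Otherwise there is an integer $N$ with
\[
N^2=k^2n^2(m^2+2b_n)=P^2+n^2(k^2m^2+2Pk).
\]
Since $n\nmid2P$, we may change the sign of $N$ so that $N=P+N_1n^2$ with $N_1\in\Z$. Then
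\[
N_1^2n^2-k^2m^2=2P(k-N_1).
\]
If $|N_1|n=km$, then $N_1=k$ and $m=n$. If not, then $|N_1|n\le2|P|(k+|N_1|)$. For large $n$ this forces $N_1=0$, and so $k\mid2P$, which is impossible. The claim is proved.

Thus, at $a=0$ and for the period $T_+$, every rational exponent lies in $\Lambda_+$. The eigenvalue $1$ of the monodromy operator is isolated and has algebraic multiplicity four, coming from $m=0$ and $m=n$.

\medskip\noindent\textbf{Step 2. No pair is persistent.}
For small $a\ne0$, the vectors $(\ii v,-\ii\bar v)(0)$ and $(v_t,\bar v_t)(0)$ are fixed by the monodromy operator. They are linearly independent, because $|v|^2=\rho+2a\sqrt\rho\,\re w+O(a^2)$ depends on $t$. Both have the form $(\varphi,-\varphi)$, so $\mathcal B$ vanishes on their span. On the other hand, $\mathcal B$ is nondegenerate on the spectral subspace of the isolated eigenvalue $1$, since the monodromy operator preserves $\mathcal B$. This subspace therefore has dimension at least four. It follows that $1$ is the only eigenvalue near $1$.

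Let $(j,\theta)$, with $\theta\in\Q\setminus\Lambda_+$, be persistent on a new patch. By Remark \ref{identity}, $jc+\theta$ is an exponent for all small $a$. At $a=0$ it is rational, so it lies in $\Lambda_+$. By the preceding paragraph it is then independent of $a$. As $c$ is not constant, we get $j=0$ and $\theta\in\Lambda_+$, a contradiction.

\medskip\noindent\textbf{Step 3. The function $d$ is independent of $c$.}
At a constant solution the system \eqref{lin} depends only on $c$. Hence, for large $n$, Proposition \ref{bif} holds simultaneously for all $\kappa$ in a fixed compact neighborhood $J_0\subset J$ of $\kappa_0$. We have
\[
c=b_n+c^{(2)}(\kappa)a^2+O(a^3),\qquad d=-b_n^2/2+d^{(2)}(\kappa)a^2+O(a^3).
\]
The ratio $d^{(2)}/c^{(2)}$ does not depend on the choice of the coordinate $a$, and it is analytic on the interval $J_0$. The Jacobian of $(c,d)$ with respect to $(a,\kappa)$ is
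\[
2a^3\,(c^{(2)})^2\,\partial_\kappa\big(d^{(2)}/c^{(2)}\big)+O(a^4).
\]
So it is enough to prove that the ratio has a nonconstant pointwise limit on $J_0$ as $n\to\infty$.

By Steps 4 and 5 of the proof of Proposition \ref{bif}, $Y_2$ converges to $Z_\infty-\frac38\beta_*\tau=:(\lambda_2,v_2)$. The problem \eqref{Zinf} has a real constant solution, so $v_2$ is a real constant by uniqueness. Put $\rho_2=2\sqrt\rho\,v_2$. We regard $b=\rho g'$ and $V=g+b$ as functions of $\rho$, and denote their derivatives by primes. Then \eqref{Zinf} reads
\[
g'\rho_2-\lambda_2=-V'/2 .
\]
For any function $\phi(\rho)$, by \eqref{weak}, the coefficient of $a^2$ in $\av{\phi(|v|^2)}$ tends to $\phi'\rho_2+\frac12(\rho\phi')'$. Moreover, $|W|^2=b(|v|^2)^2$, $\av{(\re w)^2}\to1/4$ and $[\re w]\to0$ in $L^2$. Hence
\begin{align*}
c^{(2)}&\to V'\rho_2-\lambda_2+\tfrac12(\rho V')'=b'\rho_2+\tfrac12\rho V'',\\
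d^{(2)}&\to\tfrac14\rho(V')^2-bb'\rho_2-\tfrac12(\rho bb')' .
\end{align*}
Substituting $b=\rho g'$ and $V'=2g'+\rho g''$, we obtain
\[
d^{(2)}+b\,c^{(2)}\to\tfrac14\rho(V')^2+\tfrac12\rho bV''-\tfrac12(\rho bb')'=-\tfrac14\rho^3(g'')^2 .
\]
Since $c^{(2)}\to(\rho^2g')''/8$ and $b=\theta_*$ in the limit,
\[
d^{(2)}/c^{(2)}\to-\theta_*\big(1+2\,\Theta_f(\rho)\big),\qquad\text{where }\ \kappa\rho f'(\rho)=\theta_*\neq0 .
\]
As $\kappa$ runs through $J_0$, the number $\rho$ runs through a nontrivial interval. By \eqref{H2} and analyticity, the limit is not constant. This completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Ba} L. Baroni, Kronecker flow on the infinite torus, arXiv:2604.02213.

\bibitem{BGR} J. Bernier, B. Gr\'ebert and T. Robert, Infinite dimensional invariant tori for nonlinear Schr\"odinger equations, preprint, 2024.

\bibitem{BP} J. Bernier and M. Procesi, Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations, arXiv:2610.26044.

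\bibitem{BMP} L. Biasco, J. E. Massetti and M. Procesi, Almost periodic invariant tori for the NLS on the circle, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021), 711--758.

\bibitem{Bi} G. D. Birkhoff, \emph{Dynamical Systems}, Amer. Math. Soc. Colloq. Publ. 9, 1927.

\bibitem{B96} J. Bourgain, Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations, \emph{Geom. Funct. Anal.} 6 (1996), 201--230.

\bibitem{B05} J. Bourgain, On invariant tori of full dimension for 1D periodic NLS, \emph{J. Funct. Anal.} 229 (2005), 62--94.

\bibitem{Co} H. Cong, The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation, \emph{Math. Ann.} 390 (2024), 671--719.

\bibitem{CW} W. Craig and C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993), 1409--1498.

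\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} 8 (1971), 321--340.

\bibitem{Hu} G. Huang, Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle, arXiv:2612.03140.

\bibitem{Ku} S. B. Kuksin, Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum, \emph{Funct. Anal. Appl.} 21 (1987), 192--205.

\bibitem{KP} S. B. Kuksin and J. P\"oschel, Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 143 (1996), 149--179.

\bibitem{MM} L. Markus and K. R. Meyer, Periodic orbits and solenoids in generic Hamiltonian dynamical systems, \emph{Amer. J. Math.} 102 (1980), 25--92.

\bibitem{Po} J. P\"oschel, On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 1537--1549.

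\bibitem{Ra} P. H. Rabinowitz, Free vibrations for a semilinear wave equation, \emph{Comm. Pure Appl. Math.} 31 (1978), 31--68.

\bibitem{Tr} D. Treschev, On quantum Floquet theorem, arXiv:2404.06999.

\bibitem{Vi} I. M. Vinogradov, \emph{The Method of Trigonometrical Sums in the Theory of Numbers}, Interscience, 1954.

\bibitem{Wa} C. E. Wayne, Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory, \emph{Comm. Math. Phys.} 127 (1990), 479--528.

\bibitem{WY} Y. Wu and X. Yuan, Infinite-dimensional invariant tori for the perturbed modified KdV equation, arXiv:2611.24652.

\bibitem{Zy} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, \emph{Studia Math.} 50 (1974), 189--201.

\end{thebibliography}

\end{document}
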